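% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\magnification=1200
\def\C{\Bbb C}
\def\D{\Bbb D}
\def\X{\Cal X}
\def\Y{\Cal Y}
\def\O{\Cal O}
\def\K{\Cal K}
\def\M{\Cal M}
\def\m{\frak m}
\def\DR{\operatorname{DR}}
\def\Sym{\operatorname{Sym}}
\def\Ext{\operatorname{Ext}}

\topmatter
\title Unobstructedness of Calabi-Yau local complete intersections with ample $T^1$
\endtitle
\abstract We prove that a proper Calabi-Yau local complete intersection, or an orbispace with such charts, is unobstructed as soon as its sheaf $T^1$ is ample. The singularities need not be isolated, Du Bois, normal or even reduced, and `ample' cannot be replaced by `nef' or `globally generated'. In the K\"ahler case we obtain unobstructedness for arbitrary isolated complete intersection singularities and for their small quotients nonsingular in codimension 2.
\endabstract
\endtopmatter
\document

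By the theorem of Bogomolov, Tian and Todorov, the Kuranishi space of a Calabi-Yau manifold is smooth. For singular Calabi-Yau spaces this can fail, already for canonical threefolds [G], and one would like to know which singularities are harmless.

Ran [R] proved unobstructedness for spaces nonsingular in codimension 2 which are locally finite quotients of `weakly Kleinian' singularities, a class of isolated weighted homogeneous $cDV$ points. Nodes and threefold singularities were treated in [K], [N]. For complete intersection singularities in any dimension, the strongest results known to us are those of Friedman-Laza [FL], for 1-Du Bois singularities, and of Friedman [Fr], extending Imagi [Im], for isolated Du Bois singularities when $H^1(\O)=0$. All of these ask that the singularities be mild. We show that mildness can be replaced altogether by positivity of the sheaf $T^1$ of local first-order deformations. This condition is automatic for isolated singularities, and allows singular loci of every dimension.

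As in [R], the main point is the degeneration of a Hodge-de Rham spectral sequence below the middle degree. We prove this for the derived de Rham complex, by the method of Deligne and Illusie [DI]. In characteristic $p$ that complex is not complete for its Hodge filtration, and its cohomology may have infinite dimension, so the usual dimension count breaks down. We restore it by making the cohomology sheaves of a dual complex into coherent modules over $\Sym T^1$, to which Serre vanishing applies.

\proclaim{Definition 1} An {\rm lci orbispace} of dimension $n$ is a separated complex Deligne-Mumford stack $\X$ locally of the form $[V/G]$, where $G$ is finite and $V$ is a local complete intersection of pure dimension $n$, possibly nonreduced. Its coarse space, locally $V/G$, is denoted $X$. We call $\X$ {\rm algebraic} if it is a proper algebraic stack over $\C$, and {\rm Calabi-Yau} if it is compact and its dualizing sheaf $\omega_\X$ has finite order.
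\endproclaim

Taking the groups trivial gives ordinary lci spaces. When $\X$ is algebraic we work algebraically; by GAGA this does not change its deformation functor. Let $L$ be the cotangent complex of $\X$, and put
$$
T^1=\Cal Ext^1(L,\O_\X),\qquad R=\Sym T^1 .
$$

\proclaim{Definition 2} $T^1$ is {\rm ample} if some positive power of $\O(1)$ on $\operatorname{Proj}R$ is the pullback of an ample line bundle on the coarse space of $\operatorname{Proj}R$.
\endproclaim

\demo{Remarks}
\roster
\item"1." The condition depends only on the restriction of $T^1$ to the reduced singular locus $Z$ of $\X$. It always holds if the charts $V$ have isolated singularities.
\item"2." For hypersurface singularities $T^1|_Z$ is a line bundle. If moreover $Z$ is a curve, the condition is that it have positive degree on each component.
\item"3." If $\X$ lies in a projective manifold, $T^1$ is a quotient of the normal bundle. So $T^1$ is ample whenever the normal bundle is.
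\endroster
\enddemo

\proclaim{Definition 3} A reduced lci orbispace is {\rm 1-Du Bois} at a point if, on a chart $V$ near that point, the maps $\Omega^a_V\to\underline\Omega^a_V$ to the graded pieces of the Du Bois complex {\rm [DB]} are quasi-isomorphisms for $a=0,1$.
\endproclaim

Smooth points of $\X$ are of course 1-Du Bois. We can now state the result.

\proclaim{Theorem 4} A Calabi-Yau lci orbispace $\X$ has unobstructed deformations in each of the following cases:
\roster
\item"(a)" $\X$ is algebraic and $T^1$ is ample;
\item"(b)" $\X$ is reduced and 1-Du Bois outside a finite set, and $X$ has a K\"ahler resolution.
\endroster
If in addition the stabilizers are trivial outside a subset of codimension $\ge3$, then $X$ has unobstructed deformations as well.
\endproclaim

\proclaim{Corollary 5} Let $X$ be a normal compact space, nonsingular in codimension 2, with torsion canonical class and a K\"ahler resolution. Suppose $X$ is locally $V/G$, where $V$ is a complete intersection with at most isolated singularities and $G$ is a finite group acting freely in codimension 1. Then $X$ has unobstructed deformations.
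\endproclaim

\proclaim{Corollary 6} Let $X$ be a projective lci scheme with $\omega_X$ torsion and smooth reduced singular locus. Suppose that along each positive-dimensional component $Z$ of this locus, $X$ is locally analytically $Z\times\{f=0\}$, where $f$ has an isolated singularity and is weighted homogeneous of degree 1, with weights of sum $\alpha_Z$. If each $(\alpha_Z-1)K_Z$ is ample, then $X$ has unobstructed deformations.
\endproclaim

\demo{Remark} Corollary 5 contains Theorem 4 of [R], and removes all the conditions imposed there on the isolated hypersurface singularity $V$. For trivial groups it removes the hypotheses `Du Bois' and `$H^1(\O)=0$' from ([Fr], Theorem 1.6). (Friedman allows a resolution satisfying the $\partial\bar\partial$-lemma; in his setting that is all our proof uses.) Case (b) also contains ([FL], Corollary 1.5). Its proof is a short refinement of Friedman's.

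The main result is case (a). For instance, $\alpha_Z>1$ for rational singularities, so Corollary 6 allows Du Val singularities in codimension 2 along any canonically polarized manifold. These are nowhere 1-Du Bois. Another positivity condition on $T^1$, global generation, was used in [FFR] to smooth normal crossing spaces. Example 12 shows that it cannot replace ampleness in (a).
\enddemo

\demo{Proof of theorem} Let $L\Omega^\cdot$ be Illusie's derived de Rham complex ([I], VIII.2) and $F$ its Hodge filtration. Put $\DR_k=L\Omega^\cdot/F^k$. This has graded pieces $\Lambda^aL[-a]$, $0\le a<k$, exterior powers being derived. Thus $\DR_1=\O$, and there is a triangle
$$
L[-1]\to \DR_2\to\O .
$$
In case (b) we have $L=\Omega^1$, and we use only $\DR_1$ and $\DR_2=[\O\to\Omega^1]$.

Let $H^j_{DR}$ denote $H^j(\X,R\varprojlim\DR_k)$ in case (a), and $H^j(X,\C)$ in case (b). If $\X_A$ is a deformation over $A=\C[t]/(t^{m+1})$, the natural map to $H^j(\X,\DR_k)$ factors as
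$$
H^j_{DR}\to H^j(\DR_k(\X_A/A))\to H^j(\X,\DR_k).\tag1
$$
In case (b) this is clear. In case (a) it holds because the Hodge-completed derived de Rham complexes of $\X_A$ and $\X$ over $\C$ agree. Indeed, locally both compute the de Rham cohomology of the same formal completion of a smooth variety ([I], VIII.2.2; [B2]).

The Hodge theory we need is contained in the next statement, which makes no assumption on $\omega_\X$.
\enddemo

\proclaim{Proposition 7} Let $\X$ be a compact lci orbispace of dimension $n$, and let $j<n$.
\roster
\item"(i)" In case {\rm(a)}, for every $k\ge1$,
$$
\dim H^j(\X,\DR_k)=\sum_{a<k}\dim H^{j-a}(\X,\Lambda^aL).
$$
\item"(ii)" In cases {\rm(a)} and {\rm(b)}, the map $H^j_{DR}\to H^j(\X,\DR_k)$ is onto for $k=1,2$.
\endroster
\endproclaim

Granting this, we finish the proof of the theorem; the use of (1) follows [FL] and [Fr]. By the $T^1$-lifting theorem of Ran and Kawamata, in the form [FM] which does not require prorepresentability, it suffices to show that
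$$
\Ext^1(L_{\X_A/A},\O_{\X_A})\to\Ext^1(L_{\X_{A'}/A'},\O_{\X_{A'}})\tag2
$$
is onto for every $\X_A$ as above, where $A'=A/(t^m)$.

There is a cyclic \'etale cover of $\X$ with trivial dualizing sheaf. It inherits (a) or (b) and extends uniquely over $A$, and (2) is a direct summand of the corresponding map for the cover. So we may assume $\omega_\X\cong\O_\X$.

A perfect complex of $A$-modules has a minimal model $P$, that is, a finite free complex whose differentials vanish modulo $t$. By Nakayama's lemma, $H^j(P)\to H^j(P/tP)$ is onto if and only if $d^j:P^j\to P^{j+1}$ is zero. Let $P_1,P_2,P_L$ be minimal models for the derived global sections of $\O_{\X_A}$, $\DR_2(\X_A/A)$ and $L_{\X_A/A}$. They commute with base change. (In case (b), $\Omega^1_{\X_A/A}$ is $A$-flat, since the conormal map is injective modulo $t$.)

By (1) and Proposition 7(ii), $d^j=0$ on $P_1$ and $P_2$ for all $j<n$. Hence in these degrees $H^j(P_1)$ and $H^j(P_2)$ are free and commute with base change. The map $H^j(P_2)\to H^j(P_1)$ is onto modulo $t$, again by (ii), hence onto. We obtain a split exact sequence
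$$
0\to H^{n-2}(P_L)\to H^{n-1}(P_2)\to H^{n-1}(P_1)\to0 ,
$$
and likewise for $\X$ itself. Comparing the two shows that $H^{n-2}(P_L)\to H^{n-2}(\X,L)$ is onto. So $d^{n-2}=0$ on $P_L$.

Now by duality
$$
R\Gamma(\omega_{\X_A/A})=P_1^\vee[-n],\qquad
R\operatorname{Hom}(L_{\X_A/A},\omega_{\X_A/A})=P_L^\vee[-n].
$$
The first complex has $d^0=0$, so a generator of $\omega_\X$ lifts and $\omega_{\X_A/A}$ is trivial. The second has $d^1=0$, so (2) is onto.

The last assertion is Schlessinger's argument [S]. Let $U$ be the locus of trivial stabilizers and $\iota$ its inclusion in either $\X$ or $X$. Both are Cohen-Macaulay, $X$ because $\O_{V/G}$ is a direct summand of $\O_V$. As the complement of $U$ has codimension $\ge3$, we have $\iota_*\O_U=\O$ and $R^1\iota_*\O_U=0$. By induction on the length of the Artin base, $\iota_*$ takes any deformation of $\O_U$ to a flat deformation of $\O$, and is inverse to restriction. So $\X$, $U$ and $X$ have the same deformation functor. \qed

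\demo{Proof of Proposition 7, case {\rm(b)}} Using functorial resolution of singularities, construct a cubical hyperresolution $\epsilon:\X_\cdot\to\X$ as in [GNPP]. Its terms are smooth compact stacks, projective over $\X$. The filtered complex $\underline\Omega^\cdot=R\epsilon_*\Omega^\cdot_{\X_\cdot}$ resolves $\C$, receives a map from $\Omega^\cdot_\X$, and restricts on each chart to the Du Bois complex.

The coarse spaces of the terms have quotient singularities and lie in Fujiki's class $\Cal C$, which is stable under passage to subspaces and to spaces projective over them [Fu]. So they have a Hodge decomposition, by Steenbrink's comparison with a K\"ahler resolution ([St], proof of Theorem 1.12). By ([D], 8.1), the spectral sequence of $(\underline\Omega^\cdot,F)$ degenerates at $E_1$. Thus the composite
$$
H^j(X,\C)\to H^j(\X,\DR_k)\overset u\to\longrightarrow H^j(\X,\underline\Omega^\cdot/F^k)
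$$
is onto, and it is enough to show that $u$ is injective.

Let $\Sigma$ be the finite set in (b). At its points $\O_V$ has depth $n$. The sheaf $\Omega^1_V$ has projective dimension $\le1$, hence depth $\ge n-1$. Therefore $H^j_\Sigma(\DR_k)=0$ for $j<n$ and $k=1,2$, so $H^j(\X,\DR_k)$ injects into $H^j(\X\setminus\Sigma,\DR_k)$. This restriction factors through $u$, because $\DR_k\to\underline\Omega^\cdot/F^k$ is a quasi-isomorphism off $\Sigma$. \qed
\enddemo

\demo{Proof of Proposition 7, case {\rm(a)}} By (i), all the maps $H^j(\DR_{k+1})\to H^j(\DR_k)$ are onto. Since $H^j_{DR}$ maps onto $\varprojlim H^j(\DR_k)$, (ii) follows. It remains to prove (i).

Choose a finitely generated subring of $\C$, smooth over $\Bbb Z$, with spectrum $S$, and a model $\X_S$ of $\X$. We may assume that $\X_S$ is proper, flat and lci of pure relative dimension $n$, that the orders of its stabilizers are invertible on $S$, and that its relative $T^1$ is ample.

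Let $\m\subset R$ be the ideal of elements of positive degree. An inverse system is {\it pro-zero} if each term receives the zero map from some later term.
\enddemo

\proclaim{Lemma 8} On $\X_S$, or on its base change to a field, the following hold for $b>0$.
\roster
\item"(i)" If $\Cal G$ is a coherent graded $R$-module, then $H^b(\Cal G_a)=0$ for $a\gg0$.
\item"(ii)" If $\M$ is any coherent $R$-module, then $\{H^b(\m^a\M)\}_a$ is pro-zero.
\endroster
\endproclaim

\demo{Proof} For $a\gg0$ we have $H^b(\Cal G_a)=H^b(\operatorname{Proj}R,\tilde{\Cal G}(a))$. Pushforward to the coarse space is exact, so (i) is Serre vanishing.

For (ii) use descending induction on $b$, the case $b>n$ being trivial. Choose a coherent $\O$-submodule $\Cal F$ generating $\M$. Put $\Cal G=R\otimes\Cal F$, and let $\M_1$ be the kernel of $\Cal G\to\M$. Consider
$$
0\to\M_1\cap\m^a\Cal G\to\m^a\Cal G\to\m^a\M\to0 .
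$$
The middle term is $\Cal G_{\ge a}$, which has no higher cohomology for $a\gg0$. By Artin-Rees the left terms are cofinal with the $\m^a\M_1$, so their $H^{b+1}$ is pro-zero by induction. \qed
\enddemo

By a {\it presentation} we mean an affine scheme $U$, \'etale over the stack, embedded in a smooth affine $M$ with \'etale coordinates, whose ideal $I$ is generated by a regular sequence $f_1,\dots,f_r$. With $N=(I/I^2)^\vee$ we have
$$
T^1|_U=\operatorname{coker}(T_M|_U\to N).
$$
Any two presentations of $U$ are locally dominated by their product.

\proclaim{Lemma 9} There is an $a_0$ such that $H^j(\X_s,\Lambda^aL[-a])=0$ for all $s\in S$, $a>a_0$ and $j<n$.
\endproclaim

\demo{Proof} On a presentation, $\Lambda^aL[-a]$ is the complex with $\Gamma^{a-i}(N^\vee)\otimes\Omega^i_M$ in degree $i$, where $\Gamma$ denotes divided powers. Hence $\bigoplus_a(\Lambda^aL[-a])^\vee$ is the Koszul complex $\Sym N\otimes\Lambda^\cdot T_M$, in degrees $\le0$. Its cohomology is finite over $\Sym N$ and killed by the image of $T_M$. The resulting $R$-module structure is compatible with maps of presentations, hence global.

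By Lemma 8(i), $R\Gamma(\X_S,(\Lambda^aL[-a])^\vee\otimes\omega)$ therefore lies in degrees $\le0$ for all $a$ beyond some $a_0$. This property is preserved by derived base change to $s$. Now apply Serre duality on $\X_s$. \qed
\enddemo

Fix $j<n$ and $k$. The finitely many dimensions occurring in (i) are constant on a dense open subset of $S$. Choose a closed point $s$ of this subset whose residue field $\kappa$ has characteristic $p>a_0$. It suffices to prove (i) for $\Y=\X_s$. Since $S$ is smooth over $\Bbb Z$, $\Y$ has a flat lift to $W_2(\kappa)$.

A prime will denote Frobenius twist. We regard $L\Omega^\cdot=L\Omega^\cdot_{\Y/\kappa}$, which is {\it not} completed, as a complex of $\O_{\Y'}$-modules via the relative Frobenius. Fibres and colimits of complexes are taken in the homotopy sense. We use three known facts.
\roster
\item"(A)" $L\Omega^\cdot$ is the colimit of its conjugate filtration $C_0\to C_1\to\cdots$, whose graded pieces are $\Lambda^aL_{\Y'}[-a]$ ([B1], Proposition 3.5). In particular each $C_a$ is perfect.
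\item"(B)" On a presentation, let $D$ be the divided power envelope of $I$, with divided power ideal $J$. There is a natural $\O_{U'}$-linear quasi-isomorphism $L\Omega^\cdot|_U\simeq D\otimes\Omega^\cdot_M$. It identifies $\DR_l$ with the complex whose terms are $(D/J^{[l-i]})\otimes\Omega^i_M$ ([B1], Theorem 3.27; [I], VIII.2.2).
\item"(C)" For $a<p$, we have $R\Gamma(C_a)\simeq\bigoplus_{b\le a}R\Gamma(\Y',\Lambda^bL_{\Y'}[-b])$.
\endroster
For (C), recall from [KP] that the Deligne-Illusie splitting of $\tau^{\le p-1}\Omega^\cdot$ is an equivalence of functors from smooth $W_2(\kappa)$-algebras to the derived $\infty$-category of $\kappa$. Truncate it in degrees $\le a$, apply it to simplicial polynomial resolutions of the affines \'etale over the lift of $\Y$, and take the limit over these affines.

Let $\D=R\Cal Hom_{\Y'}(-,\omega_{\Y'})$, and put
$$
\K=\varinjlim_l\ \D(\DR_l).
$$
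The composites $C_a\to L\Omega^\cdot\to\DR_l$ give compatible maps $\K\to\D C_a$. The next lemma is the key step.

\proclaim{Lemma 10} The sheaves $\M^q=\Cal H^q(\K)$ are coherent modules over $R'=\Sym T^1_{\Y'}$, and vanish for $q>0$. The cokernels of the maps $\M^q\to\Cal H^q(\D C_a)$ form a pro-zero system, and their kernels are cofinal with the submodules $\m^a\M^q$.
\endproclaim

\demo{Proof} Work first on a presentation. Since the $f_i$ form a regular sequence,
$$
D=\O_M\otimes_{\kappa[t_1,\dots,t_r]}\kappa\langle t_1,\dots,t_r\rangle,\qquad t_i\mapsto f_i .
$$
Thus $D$ is free over $\O_M/I^{[p]}$, where $I^{[p]}=(f_1^p,\dots,f_r^p)$, with basis
$$
e_\beta=\prod_i\gamma_{p\beta_i}(f_i),\qquad\beta\in\Bbb N^r .
$$
The ideals $J^{[l]}$ are cofinal with the spans of $\{e_\beta:|\beta|\ge a\}$. A vector field $\xi$ on $M$ acts on $D$ by $\nabla_\xi=\xi+\sum\xi(f_i)\partial_i$, where $\partial_i=\partial/\partial t_i$.

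The derivation $\partial_i^p$ kills $\kappa[t_1,\dots,t_r]$, so it defines an $\O_M$-linear derivation $\delta_i$ of $D$. It lowers the $i$-th index of $e_\beta$ by one, and kills $e_\beta$ if $\beta_i=0$. The $\delta_i$ commute with one another and with $\nabla$. For $v\in N'$ put $\delta_v=\sum v(f_i')\delta_i$. This defines an action of $\Sym N'$ on the complex $D\otimes\Omega_M^\cdot$.

We claim that
$$
\delta_v\gamma_l(h)=v(h')\,\gamma_{l-p}(h)\qquad(h\in I,\ l\ge0),\tag3
$$
where $\gamma_l=0$ for $l<0$. This holds for $h=f_i$. It passes from $h$ to $uh$, for $u\in\O_M$, because $\gamma_l(uh)=u^l\gamma_l(h)$ and $u'$ acts as $u^p$. It passes to sums by the Leibniz rule and the formula $\gamma_l(h_1+h_2)=\sum_i\gamma_i(h_1)\gamma_{l-i}(h_2)$. This proves (3). Since (3) determines $\delta_v$, the action does not depend on the choice of the $f_i$.

Next we dualize. The terms of $\DR_l$ in (B) are iterated extensions of locally free $\O_U$-modules. So they are maximal Cohen-Macaulay over the Gorenstein scheme $U'$, and $\D$ may be computed term by term. Hence $\K|_{U'}$ is the complex of $\omega_{U'}$-valued functionals on $D\otimes\Omega^\cdot_M$ which vanish on $e_\beta\otimes\Omega^\cdot_M$ for almost all $\beta$. With the transposed action of the $\delta_v$, this reads
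$$
\K^{-i}=\Sym N'\otimes_{\O_{U'}}\Cal Hom_{\O_{U'}}(\Omega^i_M/I^{[p]}\Omega^i_M,\ \omega_{U'}).
$$
Here $\Omega^i_M/I^{[p]}\Omega^i_M$ is locally free of finite rank over $\O_{U'}$, as the Frobenius of $M$ is finite and flat. So $\K|_{U'}$ is a bounded complex of finite projective $\Sym N'$-modules, in degrees $\le0$.

We show that the image of $T_{M'}$ in $N'$ kills its cohomology. Let $\xi$ be a coordinate vector field, so that $\xi^p=0$, and let $g=\sum\xi(f_i)\partial_i$. Jacobson's formula gives
$$
\nabla_\xi^p=\xi^p+g^p+\xi^{p-1}(g)=\sum\xi(f_i)^p\,\delta_i=\delta_v ,
$$
where $v$ is the image of $\xi'$. By Cartan's formula, $\nabla_\xi$ acts on $D\otimes\Omega^\cdot_M$ as $\nabla\iota_\xi+\iota_\xi\nabla$. So $\delta_v$ is null-homotopic via $\iota_\xi\nabla_\xi^{p-1}$. This homotopy is $\O_{U'}$-linear and shifts $F$ by a bounded amount, so it acts on $\K$. Thus $\M^q|_{U'}$ is a finite $R'$-module.

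This structure commutes with \'etale localization. Let $\phi:M_1\to M_2$ be a map of presentations of $U$. Then (3) gives $\delta_v\phi^*=\phi^*\delta_{d\phi(v)}$ for $v\in N_1'$, and $v$, $d\phi(v)$ have the same image in $T^1$. Applying this to the projections of a product, we see that the $R'$-module structure is independent of the presentation, hence global.

The remaining assertions can be checked on finitely many presentations. Let $D_a\subset D$ be the span of the $e_\beta$ with $|\beta|\le a$. This is the submodule killed by $\Sym^{a+1}N'$, so $D_a\otimes\Omega^\cdot_M$ is a subcomplex. It is perfect over $\O_{U'}$, and its dual is $\K/\frak n^{a+1}\K$, where $\frak n$ is the augmentation ideal of $\Sym N'$.

Now $\{C_a\}$ and $\{D_a\otimes\Omega^\cdot_M\}$ are two sequences of perfect complexes on the affine $U'$ with the same colimit. Perfect complexes are compact, so the two are isomorphic as ind-objects over that colimit. Dually, $\{\D C_a\}$ and $\{\K/\frak n^a\K\}$ are isomorphic as pro-objects under $\K$. Finally, by Artin-Rees,
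$$
\{\M^q/\m^a\M^q\}\to\{\Cal H^q(\K/\frak n^a\K)\}
$$
is an isomorphism of pro-objects. \qed
\enddemo

\proclaim{Lemma 11} For $j<n$ and $l\gg0$, the map $H^j(C_{a_0})\to H^j(\DR_l)$ is injective.
\endproclaim

\demo{Proof} Let $G_a$ be the fibre of $\K\to\D C_a$. By Lemma 10, $\{\Cal H^q(G_a)\}$ is pro-isomorphic to $\{\m^a\M^q\}$. Consider the spectral sequences
$$
H^b(\Y',\Cal H^q(G_a))\Rightarrow H^{b+q}(G_a),\qquad 0\le b\le n .
$$
The terms with $q>0$ are pro-zero because $\M^q=0$. Those with $b>0$ are pro-zero by Lemma 8(ii). Hence $\{H^i(G_a)\}$ is pro-zero for every $i>0$.

Put $i=n-j>0$, and choose $a>a_0$ such that $H^{i+1}(G_a)\to H^{i+1}(G_{a_0})$ is zero. Then every class in $H^i(\D C_{a_0})$ which lifts to $H^i(\D C_a)$ comes from $H^i(\K)$. But every class lifts. Indeed, the fibre of $\D C_a\to\D C_{a_0}$ is an iterated extension of complexes $\D(\Lambda^bL_{\Y'}[-b])$ with $b>a_0$, and these have no $H^{i+1}$ by Lemma 9.

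So $H^i(\K)=\varinjlim H^i(\D\DR_l)$ maps onto the finite-dimensional space $H^i(\D C_{a_0})$. The same is then true of $H^i(\D\DR_l)$ for $l\gg0$. Serre duality on $\Y'$ gives the lemma. \qed
\enddemo

We can now count dimensions. Put $h_a=\dim H^{j-a}(\Y,\Lambda^aL)$, which is unchanged by Frobenius twist. By Lemma 11, (C) and Lemma 9, for large $l>k$,
$$
\dim H^j(\DR_l)\ \ge\ \sum_{a\le a_0}h_a\ =\ \sum_{a<l}h_a .
$$
On the other hand, the Hodge filtration gives
$$
\dim H^j(\DR_l)\ \le\ \dim H^j(\DR_k)+\sum_{k\le a<l}h_a\ \le\ \sum_{a<l}h_a .
$$
So equality holds throughout, and $\dim H^j(\DR_k)=\sum_{a<k}h_a$. This proves Proposition 7, and with it Theorem 4. \qed

\demo{Proof of Corollary 5} If $\dim X\le2$ then $X$ is smooth, so assume $\dim X\ge3$. Then each $V$ is normal. By purity of the branch locus, $V\to X$ is \'etale over $X_{\text{reg}}$.

Given two charts $V_1,V_2$, let $W$ be the normalization of $V_1\times_XV_2$. Each projection $W\to V_i$ is locally finite, and \'etale outside a subset of codimension $\ge3$. Complete intersection local rings of dimension $\ge3$ are pure, that is, finite \'etale covers of the punctured spectrum extend to \'etale covers ([SGA], X.3.4). Applying this at the generic points of the branch locus shows that the projections are \'etale.

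So the $[V/G]$ glue to a reduced lci orbispace $\X$ with coarse space $X$. It has finitely many singular points and trivial stabilizers over $X_{\text{reg}}$. A power of $\omega_\X$ is trivial over $X_{\text{reg}}$, hence everywhere. Now apply Theorem 4(b). \qed
\enddemo

\demo{Proof of Corollary 6} By Theorem 4(a), it is enough to show that $B=T^1|_Z$ is ample for each $Z$. Write $\alpha=\alpha_Z$ and $\Delta=\det(I_Z/I_Z^2)$. Adjunction gives $\omega_X|_Z=K_Z\otimes\Delta\otimes B$.

Let $x_i$ be the variables of $f$, let $w_i$ be their weights, and put $f_{x_i}=\partial f/\partial x_i$. Since the $f_{x_i}$ form a regular sequence, the sheaf $\Theta$ of derivations of $\O_X$ is locally generated by the coordinate fields along $Z$, the Euler field $\sum w_ix_i\partial_{x_i}$, and the fields $f_{x_i}\partial_{x_j}-f_{x_j}\partial_{x_i}$. In particular $\Theta$ maps onto $T_Z$.

The sheaf $\Theta$ acts on $\Delta$ and on $B$ by Lie derivative, and these actions are $\O_X$-linear in the vector field. The Euler field acts by $\alpha$ on $\Delta$ and by $-1$ on $B$. The fields of the last type have divergence zero and kill $f$, so they act by zero on both.

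Thus if $c>0$ and $c\alpha$ are integers, the action on $\Delta^c\otimes B^{c\alpha}$ descends to a holomorphic connection on $Z$. This bundle is therefore numerically trivial. It follows that $K_Z\equiv(\alpha-1)B$. So $(\alpha-1)^2B\equiv(\alpha-1)K_Z$, and $B$ is ample. \qed
\enddemo

Finally we show that the hypotheses cannot be relaxed in the obvious ways.

\proclaim{Example 12} For every $n\ge2$ there is a reduced projective $n$-fold $X$ with $\omega_X\cong\O_X$ and with hypersurface singularities along a smooth elliptic curve, such that $T^1$ is globally generated and $X$ is obstructed.
\endproclaim

\demo{Proof} Let $Y\subset\Bbb P^n$ be the cone $x_1^{n+1}+\dots+x_n^{n+1}=0$. Let $E$ be an elliptic curve, and put $X=Y\times E$. The first-order deformation $\sum x_i^{n+1}=\epsilon x_0^{n+1}$ gives a global generator $\sigma$ of $T^1_X$.

Let $\Cal L$ be a nontrivial deformation of $\O_E$ over $A=\C[t]/(t^2)$. Letting $x_1,\dots,x_n$ take values in $\Cal L$ defines a bundle of cones $X_A$ over $E\times\operatorname{Spec}A$, which deforms $X$. The restriction of $T^1_{X_A/A}$ to the section of vertices is $\Cal L^{n+1}$.

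If $X$ were unobstructed, the two deformations would extend to a common one over $\C[t,\epsilon]/(t^2,\epsilon^2)$. This would give a section of $T^1_{X_A/A}$ lifting $\sigma$, and so a trivialization of $\Cal L^{n+1}$. But the class of $\Cal L^{n+1}$ in $H^1(\O_E)$ is nonzero. \qed
\enddemo

\demo{Remarks}
\roster
\item"1." For hypersurface singularities along an irreducible curve $Z$, Theorem 4(a) gives unobstructedness when $\deg T^1|_Z>0$. The example has degree $0$, so this bound is sharp. For $n\ge4$ the example is nonsingular in codimension 2. So a curve cannot be allowed in place of the finite set in Theorem 4(b) or Corollary 5.
\item"2." We have not proved the natural common generalization of (a) and (b), in which $T^1$ is ample only on the locus where $\X$ is not 1-Du Bois. Nor do we know whether nefness of $T^1$ suffices for canonical singularities; those of Example 12 are not canonical.
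\item"3." Several ideas in the proof of Proposition 7(i) have precedents. The Deligne-Illusie count was run in a range of finite-dimensional cohomology, for smooth open varieties, in [BK]. Ampleness of the normal bundle and vanishing for $\Lambda^aL$ on lci varieties are studied in [BBLSZ], in a range governed by the codimension of the singular locus. The use of $p$-curvature in Lemma 10 was suggested by the treatment of twisted de Rham complexes in [OV].
\endroster
\enddemo

\subheading{References}
\roster
\item"[BK]" Bauer, I., Kosarew, S.: `On the Hodge spectral sequence for some classes of non-complete algebraic manifolds'. Math. Ann. {\bf 284} (1989).
\item"[B1]" Bhatt, B.: `$p$-adic derived de Rham cohomology'. arXiv:1204.6560.
\item"[B2]" Bhatt, B.: `Completions and derived de Rham cohomology'. arXiv:1207.6193.
\item"[BBLSZ]" Bhatt, B., Blickle, M., Lyubeznik, G., Singh, A.K., Zhang, W.: `Stabilization of the cohomology of thickenings'. arXiv:1605.09492.
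\item"[D]" Deligne, P.: `Th\'eorie de Hodge III'. Publ. Math. IHES {\bf 44} (1974).
\item"[DI]" Deligne, P., Illusie, L.: `Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham'. Invent. Math. {\bf 89} (1987).
\item"[DB]" Du Bois, P.: `Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere'. Bull. Soc. Math. France {\bf 109} (1981).
\item"[FM]" Fantechi, B., Manetti, M.: `On the $T^1$-lifting theorem'. J. Algebraic Geom. {\bf 8} (1999).
\item"[FFR]" Felten, S., Filip, M., Ruddat, H.: `Smoothing toroidal crossing spaces'. arXiv:1908.11235.
\item"[Fr]" Friedman, R.: `Unobstructed deformations for singular Calabi-Yau varieties'. arXiv:2506.09857.
\item"[FL]" Friedman, R., Laza, R.: `Higher Du Bois and higher rational singularities'. Duke Math. J. {\bf 173} (2024).
\item"[Fu]" Fujiki, A.: `Closedness of the Douady spaces of compact K\"ahler spaces'. Publ. RIMS {\bf 14} (1978).
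\item"[G]" Gross, M.: `The deformation space of Calabi-Yau $n$-folds with canonical singularities can be obstructed'. arXiv:alg-geom/9402014.
\item"[GNPP]" Guill\'en, F., Navarro Aznar, V., Pascual Gainza, P., Puerta, F.: `Hyperr\'esolutions cubiques et descente cohomologique'. Lecture Notes in Math. 1335, Springer 1988.
\item"[I]" Illusie, L.: `Complexe cotangent et d\'eformations II'. Lecture Notes in Math. 283, Springer 1972.
\item"[Im]" Imagi, Y.: `Deformations of compact Calabi-Yau conifolds'. arXiv:2504.03243.
\item"[K]" Kawamata, Y.: `Unobstructed deformations: a remark on a paper of Z. Ran'. J. Algebraic Geom. {\bf 1} (1992).
\item"[KP]" Kubrak, D., Prikhodko, A.: `Hodge-to-de Rham degeneration for stacks'. arXiv:1910.12665.
\item"[N]" Namikawa, Y.: `On deformations of Calabi-Yau 3-folds with terminal singularities'. Topology {\bf 33} (1994).
\item"[OV]" Ogus, A., Vologodsky, V.: `Nonabelian Hodge theory in characteristic $p$'. Publ. Math. IHES {\bf 106} (2007).
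\item"[R]" Ran, Z.: `Unobstructedness of Calabi-Yau OrbiKleinfolds'. arXiv:alg-geom/9308006.
\item"[S]" Schlessinger, M.: `Rigidity of quotient singularities'. Invent. Math. {\bf 14} (1971).
\item"[SGA]" Grothendieck, A.: `Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)'. North-Holland 1968.
\item"[St]" Steenbrink, J.H.M.: `Mixed Hodge structure on the vanishing cohomology', in: `Real and complex singularities', Oslo 1976.
\endroster
\enddocument
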